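\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Optimal regularity of Kolmogorov free boundaries]
{Smoothness and optimal Gevrey regularity of regular free boundaries
for the Kolmogorov obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal Gevrey class of the regular free boundary in the
obstacle problem
\[
 \K u=\chi_{\{u>0\}},\qquad
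 \K=\Delta_x+x\cdot\nabla_y-\partial_t,\qquad x,y\in\R^m .
\]
Near any point with a half-space blow-up, the free boundary is a
\(C^\infty\) hypersurface, as conjectured by Nystr\"om. It is of Gevrey
class \(3\) if \(m\geq2\) and of Gevrey class \(2\) if \(m=1\), and in no
dimension can the exponent be lowered. Smoothness, and Gevrey regularity of
every order \(s\geq3\), also hold for variable coefficients and positive
right-hand sides of the corresponding class.

Smoothness comes from an improvement of flatness of arbitrary order, which
uses neither a monotonicity formula nor a boundary Harnack inequality. The
Gevrey bounds are proved after a partial Legendre transform. Their
optimality is shown with a moving barrier.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

This paper concerns the obstacle problem for the Kolmogorov operator
\[
 \K=\Delta_x+Y,\qquad Y=x\cdot\nabla_y-\partial_t,\qquad
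 (x,y,t)\in\R^m\times\R^m\times\R .
\]
Although it has second derivatives only in \(x\), the operator is
hypoelliptic, because \([\partial_{x_i},Y]=\partial_{y_i}\) \cite{Hor}. It
commutes with the left translations, and is homogeneous of degree two under
the dilations, given by
\[
 (\tilde x,\tilde y,\tilde t)\circ(x,y,t)
 =(\tilde x+x,\ \tilde y+y-t\tilde x,\ \tilde t+t),
 \qquad
 \delta_r(x,y,t)=(rx,r^3y,r^2t).
\]
The associated backward cylinders are
\(Q_r=B_r\times B_{r^3}\times(-r^2,0]\) and \(Q_r(P)=P\circ Q_r\). The
operator describes a particle whose velocity is a Brownian motion, and its
obstacle problem arises in the pricing of American options on an average.

Let \(\mathcal O\subset\R^{2m+1}\) be open, and let \(u\geq0\) be a
continuous distributional solution of
\begin{equation}
\label{eq:model}
 \K u=\chi_{\{u>0\}}\quad\text{in }\mathcal O .
\end{equation}
Put \(\Omega_u=\{u>0\}\), \(\Gamma_u=\mathcal O\cap\partial\Omega_u\), and
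\(u_{P,r}(Z)=r^{-2}u(P\circ\delta_rZ)\). We call \(P\in\Gamma_u\)
\emph{regular} if, for some \(e\in\R^m\setminus\{0\}\) and some sequence
\(r_j\downarrow0\),
\begin{equation}
\label{eq:regular}
 u_{P,r_j}\longrightarrow\tfrac12(x\cdot e)_+^2
 \quad\text{uniformly in }Q_1 .
\end{equation}

For the Laplace and heat operators, the study of regular points goes back to
Caffarelli \cite{Caf}, see also \cite{CPS}. Kinderlehrer and Nirenberg
\cite{KN77,KN78} completed the theory: the free boundary is analytic in the
elliptic case, while in the Stefan problem it is analytic in space and of
Gevrey class \(2\) in time. For sub-Laplacians of step two,
\(C^{1,\alpha}\) regularity is due to Danielli, Garofalo, and Petrosyan
\cite{DGP}.

For \(\K\), existence of solutions was proved in \cite{DPP}, and local
boundedness of \(D_x^2u\) and \(Yu\) in \cite{FNPP}. Three recent papers treat
the free boundary. Bowman \cite{Bow} classified the blow-ups of
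\eqref{eq:model}. He showed that a point at which the contact set satisfies
a thickness condition is regular, and that nearby \(\Gamma_u\) is a graph
\(x_m=\psi(x',y,t)\) with \(\psi\in C^{0,1}_{x'}\cap C^{0,1/2}_{y,t}\).
Using his boundary Harnack inequality \cite{NysA}, Nystr\"om
\cite[Theorem~1.1]{NysB} proved that this graph is of intrinsic class
\(C^{1,\beta}_{\K}\) for some \(\beta\in(0,1)\). This does not imply that
\(\psi\) is Lipschitz in \(y\) or \(t\). In \cite[Section~9]{NysB} he
conjectured smoothness and proposed \(C_{\K}^{2,\gamma}\) as a first goal.
Jeon, Kim, and Oh \cite[Theorem~1.1]{JKO} then considered \(m=1\), with smooth
variable coefficients, under the assumption \(|u_y|+|u_t|\leq Cu_x\). They
proved that all free-boundary points are regular and that \(\psi\) is
\(C^{1,\gamma}\) in the Euclidean sense. They left open whether \(\psi\) is
smooth, and whether it is even differentiable without their assumption.

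\subsection{Main results}

A smooth function \(\phi\) belongs to the Gevrey class \(G^s\), \(s\geq1\),
if on each compact set
\(|\partial^\gamma\phi|\leq C^{|\gamma|+1}(|\gamma|!)^s\) for all
multi-indices \(\gamma\). Set
\[
 s_1=2,\qquad s_m=3\quad\text{for }m\geq2 .
\]

\begin{theorem}
\label{thm:main}
Let \(u\geq0\) solve \eqref{eq:model}, and let \(P_0\in\Gamma_u\) be regular.
After one orthogonal transformation is applied to both \(x\) and \(y\), there
is a neighborhood of \(P_0\) in which
\begin{equation}
\label{eq:graph}
 \Omega_u=\{x_m>\psi(x',y,t)\},\qquad \Gamma_u=\{x_m=\psi(x',y,t)\},
\end{equation}
where \(\psi\in G^{s_m}\). In this neighborhood every free-boundary point is
regular, and \(\sqrt{2u}\) is \(C^\infty\) in \(\Omega_u\) up to \(\Gamma_u\).
\end{theorem}

The thickness hypothesis of \cite[Theorem~1.1]{NysB} implies
\eqref{eq:regular}, by the results of \cite{Bow} recorded in
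\cite[Theorem~3.1(i)]{NysB}. Theorem~\ref{thm:main} therefore applies under
that hypothesis and proves the conjecture. Its exponent is the best possible.

\begin{theorem}
\label{thm:sharp}
For every \(m\geq1\) there is a bounded solution \(u\geq0\) of
\eqref{eq:model} in \(\{|x|<1\}\) with the following properties. The origin
is a regular point, the contact set contains \(\{x_m\leq0\}\), and
\eqref{eq:graph} holds near the origin. For no \(s<s_m\) does \(\psi\) belong
to \(G^s\) in a neighborhood of the origin.
\end{theorem}

We prove Theorem~\ref{thm:main} for the more general problem
\begin{equation}
\label{eq:general}
 \cL u=f\chi_{\{u>0\}},\quad u\geq0,\qquad
 \cL=\sum_{i,j=1}^m a_{ij}\partial_{x_ix_j}+b\cdot\nabla_x+c+Y .
\end{equation}
Here \(a,b,c,f\in C^\infty(\mathcal O)\), the matrix \(a\) is symmetric and
positive definite, \(f>0\), and \(c\leq0\). The last condition can always be
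arranged locally by multiplying \(u\) by an exponential in \(t\). Solutions
are again continuous, and regular points are again defined by
\eqref{eq:regular}.

\begin{theorem}
\label{thm:general}
Let \(u\) solve \eqref{eq:general}, and let \(P_0\in\Gamma_u\) be regular.
After a linear change of variables \((x,y,t)\mapsto(Sx,Sy,t)\), with \(S\)
orthogonal if \(a(P_0)=I\), the following hold near \(P_0\).
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The representation \eqref{eq:graph} holds with \(\psi\in C^\infty\),
all free-boundary points are regular, and \(\sqrt{2u}\) is \(C^\infty\) in
\(\Omega_u\) up to \(\Gamma_u\).
\item If \(a,b,c,f\in G^s\) with \(s\geq3\), then \(\psi\in G^s\).
\item If \(m=1\), \(\cL=\K\), and \(f\in G^s\) with \(s\geq2\), then
\(\psi\in G^s\).
\end{enumerate}
\end{theorem}

After time reversal, the problem of \cite{JKO} has the form
\eqref{eq:general}. Part (i) thus shows that the free boundaries of
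\cite[Theorem~1.1]{JKO} are smooth.

\subsection{Discussion of the proof}

The proofs in \cite{NysB,JKO} study quotients of derivatives of \(u\), and
must deal with the commutators of these derivatives with the operator. We
postpone all differentiation of the problem until smoothness is known.
Instead we compare \(u\) with \(\frac12\ell_+^2\), where \(\ell\) is a
polynomial close to \(x_m\) such that \(\frac12\cL(\ell^2)-f\) vanishes to
high order. The normalized difference is an approximate subsolution where it
is positive and an approximate supersolution where it is negative. It
converges to a solution of the Dirichlet problem for \(\K\) in
\(\{x_m>0\}\). This half-space is invariant under enough left translations to
make the limit smooth, and the Taylor polynomial of the limit improves
\(\ell\). The scheme follows the compactness method of Savin \cite{Sav} and
De Silva \cite{DS}. Polynomial approximate solutions are used in a similar
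way by De Silva and Savin \cite{DSS}, and an obstacle problem is linearized,
at singular points, by Savin and Yu \cite{SY}.

For the Gevrey bounds we flatten \(\Gamma_u\) by the partial Legendre
transform of \cite{KN77}. We then estimate tangential derivatives by
induction on their order \(N\), in the tradition of \cite{Fri,KN78}. No
boundary Schauder theory is needed: an intrinsic Lipschitz estimate at a
scale \(\rho\approx N^{-s/3}\) gains one derivative at the cost
\(\rho^{-3}\approx N^s\). To localize in \(x\) we need \(N\rho\lesssim1\),
that is, \(s\geq3\). This is also the exponent in the interior linear theory
of Derridj and Zuily \cite{DZ} and of Chen, Li, and Xu \cite{CLX}. When
\(m=1\) there is no tangential \(x\)-variable, and we can localize in
\((y,t)\) alone.

The examples rest on one-sided propagation. In \(\{x_m>0\}\) the drift in
\(y_m\) has a sign, so \(-y_m\) acts as a second time variable, of
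homogeneous degree three. We construct a free boundary that is flat for
\(y_m\geq0\) and whose height reaches \(\exp(-C|y_m|^{-1/2})\) at points with
\(y_m<0\) that tend to the origin. The disturbance travels along the boundary
in the \(x_1\)-direction, which requires \(m\geq2\). For \(m=1\) the same
construction is carried out with \(t\), which has degree two.

\subsection{Organization of the paper}

Section~\ref{sec:geometry} fixes notation, and Section~\ref{sec:prelim}
contains the linear estimates. Expansions of arbitrary order are obtained in
Section~\ref{sec:flat} and turned into smoothness in
Section~\ref{sec:smooth}. Section~\ref{sec:gevrey} completes the proofs of
Theorems~\ref{thm:main} and~\ref{thm:general}. Theorem~\ref{thm:sharp} is
proved in Section~\ref{sec:sharp}, and Section~\ref{sec:remarks} lists some
consequences and remaining questions.

\section{Kolmogorov geometry and normalization}
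\label{sec:geometry}

We write \(Z=(x,y,t)\), \(x=(x',x_m)\), \(y=(y',y_m)\), \(\tau=(x',y,t)\), and
\[
 U=\tfrac12(x_m)_+^2 .
\]
We identify \(e_m\) with \((e_m,0,0)\). The norms \(|Z|\) and
\(\|\cdot\|_{C^n}\) are Euclidean, and \(\|\cdot\|\) is the supremum norm on
\(Q_1\). Since
\(Z^{-1}\circ\tilde Z=(\tilde x-x,\tilde y-y+(\tilde t-t)x,\tilde t-t)\), we
have, for bounded \(Z\) and \(r\),
\begin{align}
 |\tilde Z-Z|\leq r^3,\ \tilde t\leq t
 &\quad\Longrightarrow\quad \tilde Z\in Q_{Cr}(Z),
 \label{eq:geo1}\\
 \tilde Z\in Q_r(Z)
 &\quad\Longrightarrow\quad
 |\tilde x-x|\leq r,\quad|\tilde y-y|+|\tilde t-t|\leq Cr^2 .
 \label{eq:geo2}
\end{align}

Give \(x\), \(t\), and \(y\) the degrees \(1\), \(2\), and \(3\). Let
\(\cP_k\) be the space of polynomials of weighted degree at most \(k\), and let
\(\pi_k\phi\in\cP_k\) be the corresponding Taylor polynomial of \(\phi\) at
the origin. The projection \(\pi_k\) commutes with dilations, and
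\(\K\pi_{k+2}=\pi_k\K\). By Taylor's formula,
\begin{equation}
\label{eq:taylor}
 |\phi-\pi_k\phi|\leq C\|\phi\|_{C^{k+1}(Q_1)}\,r^{k+1}
 \quad\text{in }Q_r,\qquad 0<r\leq1 .
\end{equation}

The function \(u_{P,r}\) solves \eqref{eq:general} with right-hand side
\(f_{P,r}=f(P\circ\delta_r\,\cdot)\) and with the operator \(\cL_{P,r}\) whose
coefficients are \(a\), \(rb\), and \(r^2c\), evaluated at
\(P\circ\delta_rZ\). If \eqref{eq:regular} holds at \(P_0\), then passing to
the limit in \(\{x\cdot e>0\}\) gives \(a(P_0)e\cdot e=f(P_0)\). The maps
\((x,y,t)\mapsto(Sx,Sy,t)\) preserve \(Y\), the group law, and the dilations.
We apply a left translation and such a map, divide \(u\) and \(f\) by
\(f(P_0)\), and multiply the \(r_j\) by a constant. This reduces
Theorem~\ref{thm:general} to the case
\begin{equation}
\label{eq:normalized}
 P_0=0,\qquad a(0)=I,\qquad f(0)=1,\qquad
 u_{0,r_j}\to U\ \text{ uniformly in }Q_2 .
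\end{equation}
These changes of variables are affine, so they preserve the Gevrey classes.

Fix a ball \(\mathcal O_0\Subset\mathcal O\) about the origin in which
\(\frac12I\leq a\leq2I\) and \(\frac12\leq f\leq2\). We call
\((u_{P,r},\cL_{P,r},f_{P,r})\) an \emph{admissible triple} if \(r\leq1\) and
\(\overline{Q_r(P)}\subset\mathcal O_0\). The coefficients and right-hand
sides of admissible triples are bounded in every \(C^n(Q_1)\). Constants may
depend on these bounds, but not on \(P\) or \(r\). If an admissible triple is
rescaled from a subcylinder of \(Q_1\), the result is again admissible.

\section{Preliminaries on interior and boundary estimates}
\label{sec:prelim}

In this section \(\cL\) is either \(\K\) or the operator of an admissible
triple. Differential inequalities are understood in distributions, in the
interior of the set concerned.

\subsection{Interior estimates and comparison}

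We use the following standard facts. Let \(w\) be bounded and continuous in
\(Q_1\), with \(\cL w\) bounded. Then \(D_x^2w\) and \(Yw\) are locally in
\(L^p\) for every \(p<\infty\) \cite{RS}, and
\begin{equation}
\label{eq:lip}
 \osc_{Q_\rho}w\leq C\rho\,(\|w\|+\|\cL w\|),\qquad 0<\rho\leq1 .
\end{equation}
This follows from the interior \(L^p\) estimates and the embedding of the
intrinsic Sobolev space into \(C^{1,\alpha}_{\K}\) for large \(p\), see
\cite{BCM,DPP}. If \(\cL w\) is smooth, so is \(w\), and the subelliptic
estimates \cite{Hor,Kohn} and Sobolev's inequality give
\begin{equation}
\label{eq:interior}
 \|w\|_{C^n(Q_{1/2})}\leq
 C_n\bigl(\|w\|+\|\cL w\|_{C^{n+m+1}(Q_1)}\bigr).
\end{equation}
The constants depend only on \(m\), \(n\), the ellipticity, and finitely many
derivatives of the coefficients. Both estimates are valid up to the top of the
cylinder. Indeed, after extending the coefficients and the right-hand side,
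one continues \(w\) to positive times by solving a Cauchy problem whose datum
is a cutoff of \(w(\cdot,0)\).

\begin{lemma}
\label{lem:comparison}
Let \(D\) be open, and let \(w\in C(D)\) be bounded above with \(\cL w\geq0\)
in \(\{w>0\}\). Let \(\Xi\in C^2(D)\) satisfy \(\Xi\geq0\) and \(\cL\Xi<0\).
Suppose that \(\limsup w\leq0\) along every sequence that leaves all compact
subsets of \(D\) and on which \(\Xi\) is bounded. Then \(w\leq0\).
\end{lemma}

\begin{proof}
Otherwise, for small \(\eta>0\), the function \(w-\eta\Xi\) attains a maximum
\(\mu>0\) in \(D\). For operators with smooth coefficients whose leading
matrix has a smooth square root, continuous distributional subsolutions are
viscosity subsolutions \cite{Ish}. Hence \(\cL(\eta\Xi+\mu)\geq0\) at the
maximum point. This is impossible, since \(c\leq0\).
\end{proof}

For subsets of \(Q_1\) we take \(\Xi=1/|t|\), so that no boundary condition is
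needed at \(t=0\).

\begin{lemma}
\label{lem:nondeg}
There is \(c_0>0\) such that, for every admissible triple \((u,\cL,f)\),
\[
 \sup_{Q_r(Z)}u\geq c_0r^2
 \quad\text{if }Z\in\overline{\Omega_u}\text{ and }Q_r(Z)\subset Q_1 .
\]
\end{lemma}

\begin{proof}
This is the usual argument of \cite{Caf}. By rescaling and continuity, assume
\(Z=0\), \(r=1\), and \(u(0)>0\). Choose \(c_0\) so that
\(\phi=c_0(|x|^2+|y|^2-t)\) satisfies \(\cL\phi\leq\frac12\leq f\). If
\(\sup_{Q_1}u<c_0\), then Lemma~\ref{lem:comparison} gives \(u\leq\phi\), and
hence \(u(0)=0\), a contradiction.
\end{proof}

\subsection{Non-characteristic boundaries}

\begin{lemma}
\label{lem:boundary}
Let \(h\in C^2(\overline{Q_1})\) satisfy \(|\nabla_xh|\geq1\) and
\(|Dh|+|D^2h|\leq M\). Let \(w\in C(\overline{Q_1})\) vanish on
\(\{h\leq0\}\), with \(|w|\leq1\). The following hold with \(C=C(M)\).
\begin{enumerate}[label=\textnormal{(\alph*)}]
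\item If \(\cL w\geq-1\) in \(\{w>0\}\), then \(w\leq Ch_+\) in \(Q_{1/2}\).
\item If \(|\cL w|\leq1\) in \(\{h>0\}\), then \(\osc_{Q_\rho}w\leq C\rho\)
for \(0<\rho\leq1\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(Z_1\in Q_{1/2}\). In (a) we may assume \(0<h(Z_1)<1\). In
\(Q_1\cap\{0<h<1\}\) we have
\(\cL(1-e^{-\lambda h})\leq e^{-\lambda h}(C\lambda-\lambda^2/2)\). If first
\(\lambda\) and then \(A\) are chosen large, the function
\[
 \phi=A(1-e^{-\lambda h})+4|Z-Z_1|^2
\]
satisfies \(\cL\phi\leq-1\) there. It is nonnegative, and it is at least \(1\)
where \(h=1\) and on the sides and bottom of \(Q_1\). By
Lemma~\ref{lem:comparison}, \(w(Z_1)\leq\phi(Z_1)\leq A\lambda h(Z_1)\).

For (b), note that \(|h-h(0)|\leq3M\rho\) in \(Q_\rho\), and put
\(\rho_0=\min\{\frac12,h_+(0)/(4M)\}\). If \(\rho\geq\rho_0\), then
\(|w|\leq C\rho\) in \(Q_\rho\). This follows from (a), applied to \(\pm w\),
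when \(\rho<\frac12\), and is trivial otherwise. If \(\rho<\rho_0\), we apply
\eqref{eq:lip} in \(Q_{\rho_0}\subset\{h>0\}\) and obtain
\(\osc_{Q_\rho}w\leq C(\rho/\rho_0)(C\rho_0+\rho_0^2)\).
\end{proof}

\begin{lemma}
\label{lem:halfspace}
For each \(k\geq0\) there is \(C_1=C_1(m,k)\) with the following property.
Let \(w\in C(Q_{1/4})\) satisfy \(|w|\leq1\), \(w=0\) in \(\{x_m\leq0\}\), and
\(\K w=0\) in \(\{x_m>0\}\). Then there is \(q\in\cP_{k+1}\) such that
\[
 \K(x_mq)=0,\qquad\|q\|\leq C_1,\qquad
 |w-(x_m)_+q|\leq C_1r^{k+3}\ \text{ in }Q_r,\quad r\leq\tfrac18 .
\]
\end{lemma}

\begin{proof}
We iterate a H\"older estimate on differences, as in \cite[Section~5.3]{CC}.
Let \(\mathscr H_r\) be the space of bounded continuous functions on \(Q_r\)
that vanish for \(x_m\leq0\) and are \(\K\)-harmonic for \(x_m>0\), with the
supremum norm. Lemma~\ref{lem:boundary}(b), translated and rescaled, and
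\eqref{eq:geo1} give
\begin{equation}
\label{eq:third}
 |w(Z)-w(\tilde Z)|\leq C_{r,r'}\|w\|_{\mathscr H_r}|Z-\tilde Z|^{1/3},
 \qquad Z,\tilde Z\in Q_{r'},\quad r'<r .
\end{equation}
Let \(e\) be \((0,0,-1)\) or a coordinate vector in \(x'\) or \(y\). The
points \(\theta e\) form a one-parameter subgroup, and left translation by
them preserves \(\K\) and \(x_m\). So for small \(\theta>0\) the difference
\(\Delta_\theta w(Z)=w(\theta e\circ Z)-w(Z)\) lies in \(\mathscr H_{r'}\).

Four applications of \eqref{eq:third}, on nested cylinders, give
\(|\Delta_\theta^4w|\leq C\theta^{4/3}\|w\|_{\mathscr H_r}\). Marchaud's
inequality \cite[Chapter~2, Theorem~8.1]{DL} shows that a continuous function
on a compact interval whose fourth differences are \(O(\theta^{4/3})\) is
Lipschitz, with the corresponding bound. Applied to
\(\theta\mapsto w(\theta e\circ Z)\), it gives
\(|\Delta_\theta w|\leq C\theta\|w\|_{\mathscr H_r}\) on smaller cylinders. By
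\eqref{eq:third}, the quotients \(\Delta_\theta w/\theta\) are then locally
equicontinuous. Consequently each of the fields
\[
 \partial_t,\qquad\partial_{y_i}\ \ (i\leq m),\qquad
 \partial_{x_j}-t\partial_{y_j}\ \ (j<m)
\]
maps \(\mathscr H_r\) boundedly into \(\mathscr H_{r'}\).

By iteration, all derivatives \(\partial_\tau^\gamma w\) are bounded in
\(Q_{1/8}\cap\{x_m>0\}\). The equation \(w_{x_mx_m}=-\Delta_{x'}w-Yw\) bounds
\(\partial_{x_m}^2\partial_\tau^\gamma w\), interpolation bounds
\(\partial_{x_m}\partial_\tau^\gamma w\), and differentiating the equation
bounds all other derivatives. Thus \(w\) is smooth on the closure of this half
cylinder. Since \(w=0\) for \(x_m=0\), we have \(\pi_{k+2}w=x_mq\) with
\(q\in\cP_{k+1}\), and \(\K(x_mq)=\pi_k\K w=0\). Taylor's formula finishes the
proof.
\end{proof}

\section{Improvement of flatness of arbitrary order}
\label{sec:flat}

Fix \(k\geq0\). Constants may now depend on \(k\). For an admissible triple
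\((u,\cL,f)\) and \(\ell\in\cP_{k+1}\), put
\[
 \cN(\ell)=\tfrac12\cL(\ell^2)-f,\qquad
 \varpi=\|(a-I,\,b,\,c,\,f-1)\|_{C^{k+2}(Q_1)} .
\]
Rescaling at the origin by \(r\leq1\) does not increase \(\varpi\). If at the
same time \(\ell\) is replaced by \(r^{-1}\ell\circ\delta_r\), then
\(\cN(\ell)\) is replaced by \(\cN(\ell)\circ\delta_r\).

\begin{lemma}
\label{lem:correct}
If \(\varpi+\|\ell-x_m\|\) is sufficiently small, there is
\(\tilde\ell\in\cP_{k+1}\) with \(\pi_k\cN(\tilde\ell)=0\) and
\(\|\tilde\ell-\ell\|\leq C\|\pi_k\cN(\ell)\|\).
\end{lemma}

\begin{proof}
The map \(Tq=\K(x_mq)\) sends \(\cP_{k+1}\) onto \(\cP_k\). Indeed, for a
monomial \(x_m^j\phi(\tau)\in\cP_k\),
\[
 \K(x_m^{j+2}\phi)=(j+2)(j+1)x_m^j\phi+x_m^{j+2}\K\phi .
\]
The last term lies in \(\cP_k\) and contains a higher power of \(x_m\), so
descending induction on \(j\) applies. Let \(T^{-1}\) be a right inverse.

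The differential of \(\pi_k\cN\) at \(\ell\) is \(q\mapsto\pi_k\cL(\ell q)\),
which differs from \(T\) by \(O(\varpi+\|\ell-x_m\|)\). Hence
\(h\mapsto h-\pi_k\cN(\ell+T^{-1}h)\) has Lipschitz constant at most
\(\frac12\) on a fixed ball about \(0\) in \(\cP_k\). Its value at \(0\) is
small, so it has a fixed point with \(\|h\|\leq2\|\pi_k\cN(\ell)\|\). Take
\(\tilde\ell=\ell+T^{-1}h\).
\end{proof}

\begin{lemma}
\label{lem:improve}
There are \(\rho,\kappa\in(0,1)\) with the following property. Suppose that
\(\varpi\leq\kappa\), \(\|\ell-x_m\|\leq\kappa\), \(0<\eps\leq\kappa\), and
\[
 \pi_k\cN(\ell)=0,\qquad\|\cN(\ell)\|\leq\kappa\eps,\qquad
 \|u-\tfrac12\ell_+^2\|\leq\eps .
\]
Then there is \(\tilde\ell\in\cP_{k+1}\) such that
\[
 \pi_k\cN(\tilde\ell)=0,\qquad\|\tilde\ell-\ell\|\leq2C_1\eps,\qquad
 |u-\tfrac12\tilde\ell_+^2|\leq\eps\rho^{k+5/2}\ \text{ in }Q_\rho .
\]
\end{lemma}

\begin{proof}
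Fix \(\rho\leq\frac18\) with \(C_1\rho^{1/2}\leq\frac12\). Suppose that the
assertion fails for \(\kappa_j\to0\), with data
\(u_j,\cL_j,f_j,\ell_j,\eps_j\). Put
\(w_j=\eps_j^{-1}\bigl(u_j-\frac12(\ell_j)_+^2\bigr)\). Then \(|w_j|\leq1\) and
\[
 \eps_j\cL_jw_j
 =f_j\bigl(\chi_{\{u_j>0\}}-\chi_{\{\ell_j>0\}}\bigr)
  -\cN_j(\ell_j)\chi_{\{\ell_j>0\}} .
\]
We have \(u_j>0\) where \(w_j>0\), and \(\ell_j>0\) where \(w_j<0\). Therefore
\begin{equation}
\label{eq:signs}
 \cL_jw_j\geq-\kappa_j\ \text{ in }\{w_j>0\},\qquad
 \cL_jw_j\leq\kappa_j\ \text{ in }\{w_j<0\}.
\end{equation}

Let \(\eta_j=\kappa_j^{1/3}\), with \(j\) large. In
\(Q_1\cap\{x_m<-\eta_j/2\}\) we have \(\ell_j<0\), and so
\(u_j\leq\kappa_j<c_0\eta_j^2/4\). By Lemma~\ref{lem:nondeg}, \(u_j\) and
\(w_j\) vanish in \(Q_{1/2}\cap\{x_m\leq-\eta_j\}\). Now \eqref{eq:signs} and
Lemma~\ref{lem:boundary}(a), applied to \(\pm w_j\) in \(Q_{1/2}\), give
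\[
 |w_j|\leq C(x_m+\eta_j)_+\quad\text{in }Q_{1/4}.
\]
In \(Q_1\cap\{x_m>\eta_j\}\) both \(\ell_j\) and \(u_j\) are positive, so
\(|\cL_jw_j|\leq\kappa_j\). By \eqref{eq:lip}, the \(w_j\) are equicontinuous
on \(Q_{1/4}\cap\{x_m\geq\eta\}\) for each \(\eta>0\). A subsequence therefore
converges uniformly in \(Q_{1/4}\) to a function \(w\) as in
Lemma~\ref{lem:halfspace}. Let \(q\) be the polynomial given by that lemma.

Since \(\pi_k\cL_j(\ell_jq)\to\K(x_mq)=0\),
\[
 \pi_k\cN_j(\ell_j+\eps_jq)
 =\eps_j\pi_k\cL_j(\ell_jq)+O(\eps_j^2)=o(\eps_j).
\]
Lemma~\ref{lem:correct} provides \(\tilde\ell_j=\ell_j+\eps_jq+o(\eps_j)\)
with \(\pi_k\cN_j(\tilde\ell_j)=0\). As \(z\mapsto\frac12z_+^2\) is
\(C^{1,1}\), we have, uniformly in \(Q_1\),
\[
 \tfrac12(\tilde\ell_j)_+^2-\tfrac12(\ell_j)_+^2
 =\eps_j(x_m)_+q+o(\eps_j).
\]
Thus \(\eps_j^{-1}\bigl(u_j-\frac12(\tilde\ell_j)_+^2\bigr)\) converges
uniformly in \(Q_\rho\) to \(w-(x_m)_+q\), which is bounded there by
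\(\frac12\rho^{k+5/2}\). So \(\tilde\ell_j\) has the required properties for
large \(j\), a contradiction.
\end{proof}

\begin{proposition}
\label{prop:expansion}
There are \(\eps_0,C>0\) such that the following holds for
\(0<\eps\leq\eps_0\). If \(0\in\Gamma_u\), \(\varpi\leq\eps^2\), and
\(\|u-U\|\leq\eps^2\), then there is \(\ell\in\cP_{k+1}\) with
\(\ell(0)=0\), \(\|\ell-x_m\|\leq C\eps\), \(\pi_k\cN(\ell)=0\), and
\begin{equation}
\label{eq:expansion}
 |u-\tfrac12\ell_+^2|\leq C\eps r^{k+5/2}\quad\text{in }Q_r,
 \qquad0<r\leq1 .
\end{equation}
\end{proposition}

\begin{proof}
Let \(r_n=\rho^n\). We construct \(\ell_n\in\cP_{k+1}\) such that
\begin{equation}
\label{eq:step}
 \pi_k\cN(\ell_n)=0,\qquad
 |u-\tfrac12(\ell_n)_+^2|\leq\eps r_n^{k+5/2}\quad\text{in }Q_{r_n},
\end{equation}
and such that the coefficients of weighted degree \(j\) of
\(\ell_{n+1}-\ell_n\) are bounded by \(C\eps r_n^{k+3/2-j}\).
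Lemma~\ref{lem:correct}, applied to \(x_m\), gives \(\ell_0\) with
\(\|\ell_0-x_m\|\leq C\eps^2\), and \eqref{eq:step} holds for \(n=0\).

Suppose that \(\ell_0,\dots,\ell_n\) have been found. Since \(j\leq k+1\), the
coefficient bounds are summable. Hence \(q=\ell_n-x_m\) satisfies
\(\|q\|\leq C\eps\), with \(C\) independent of \(n\). Write
\[
 \cN(\ell_n)=\K(x_mq)
 +\bigl[\tfrac12\K(q^2)+\tfrac12(\cL-\K)(\ell_n^2)+1-f\bigr].
\]
The first term is in \(\cP_k\), and the bracket is \(O(\eps^2)\) in
\(C^{k+1}(Q_1)\). Since \(\pi_k\cN(\ell_n)=0\), \eqref{eq:taylor} gives
\begin{equation}
\label{eq:residual}
 |\cN(\ell_n)|\leq C\eps^2r_n^{k+1}\leq\kappa\eps r_n^{k+1/2}
 \quad\text{in }Q_{r_n}.
\end{equation}

Let \(\hat u=u_{0,r_n}\) and \(\hat\ell=r_n^{-1}\ell_n\circ\delta_{r_n}\). Then
\[
 \|\hat\ell-\hat\ell(0)-x_m\|\leq C\eps,\qquad
 \|\hat u-\tfrac12\hat\ell_+^2\|\leq\eps r_n^{k+1/2}\leq\eps .
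\]
From \(\hat u(0)=0\) we get \(\hat\ell(0)\leq\sqrt{2\eps}\). By
Lemma~\ref{lem:nondeg}, \(\hat u>\eps\) at some point of \(Q_{C\sqrt\eps}\).
At that point \(\hat\ell>0\), so \(\hat\ell(0)\geq-C\sqrt\eps\). Hence
\(\|\hat\ell-x_m\|\leq C\sqrt\eps\leq\kappa\). In view of \eqref{eq:residual},
Lemma~\ref{lem:improve} applies to \(\hat u\) and \(\hat\ell\), with
\(\eps r_n^{k+1/2}\) in place of \(\eps\). Scaling back gives \(\ell_{n+1}\).

The coefficient bounds show that \(\ell_n\) converges to some \(\ell\), with
\(|\ell-\ell_n|\leq C\eps r_n^{k+3/2}\) in \(Q_{r_n}\). We have also seen that
\(|\ell_n|\leq2r_n\) in \(Q_{r_n}\). Thus \(\ell(0)=0\), and
\eqref{eq:expansion} follows from \eqref{eq:step}.
\end{proof}

\section{Smoothness of the regular free boundary}
\label{sec:smooth}

\begin{proof}[Proof of Theorem~\ref{thm:general}\textnormal{(i)}]
Assume \eqref{eq:normalized}. Fix \(n\geq2\), let \(k=3n\), and fix a small
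\(\eps\leq\eps_0\).

\smallskip\noindent\emph{Step 1: flatness at neighboring points.}
Put \(\eta=\eps^2/4\). Replace \((u,\cL,f)\) by its rescaling at the origin at
the scale \(r_j\), with \(j\) large. Then the triples centered at
\(P=ze_m\), \(|z|\leq\eta\), with radius \(1\), are admissible and satisfy
\begin{equation}
\label{eq:nearby}
 \varpi<\eps^2,\qquad\|u_{P,1}-U\|<\eps^2 .
\end{equation}
Moreover \(u(\eta e_m)>0\) and \(\sup_{Q_\eta(-\eta e_m)}u<c_0\eta^2\). By
continuity, these strict inequalities persist when the points are moved
slightly, also to later times. Using Lemma~\ref{lem:nondeg}, we obtain
\(\mathcal V=\{|x_m|\leq\eta,\ |\tau|<\eta'\}\) such that \eqref{eq:nearby}
holds for all \(P\in\mathcal V\), with \(u>0\) on the face \(x_m=\eta\) and
\(u=0\) on the face \(x_m=-\eta\).

\smallskip\noindent\emph{Step 2: the graph.}
Each segment in \(\mathcal V\) that joins these faces in the direction
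\(e_m\) contains a point \(P\in\Gamma_u\). For any such \(P\),
Proposition~\ref{prop:expansion} applied to \(u_{P,1}\) gives a polynomial
\(\ell_P\). It follows that
\(u_{P,r}\to\frac12(x\cdot\nabla_x\ell_P(0))_+^2\), so \(P\) is regular. It
also follows that
\[
 |u_{P,1}-U|\leq C\eps r^2\quad\text{in }Q_r,\qquad0<r\leq1 .
\]
Let \(0<z<\frac12\). Since \(\eps\) is small, \(u(P+ze_m)>0\). On
\(Q_z(-ze_m)\subset Q_{2z}\cap\{x_m<0\}\) we have
\(u_{P,1}\leq4C\eps z^2<c_0z^2\), so \(u(P-ze_m)=0\) by
Lemma~\ref{lem:nondeg}. Thus the segment contains exactly one free-boundary
point, and \eqref{eq:graph} holds in \(\mathcal V\). The function \(\psi\) is
continuous because its graph is relatively closed.

\smallskip\noindent\emph{Step 3: bounds for \(g=\sqrt{2u}\).}
Write a point of \(\Omega_u\cap\mathcal V\) as \(P+de_m\), with
\(P\in\Gamma_u\) and \(d>0\). Let \(\hat u=u_{P,d}\) and
\(\hat\ell=d^{-1}\ell_P\circ\delta_d\). In \(Q_{1/2}(e_m)\subset Q_2\),
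\[
 \hat\ell\geq\tfrac14,\qquad
 |\hat u-\tfrac12\hat\ell^2|\leq C\eps d^{k},\qquad
 \cL_{P,d}(\hat u-\tfrac12\hat\ell^2)=-\cN_P(\ell_P)\circ\delta_d ,
\]
where \(\cN_P\) is formed with \(\cL_{P,1}\) and \(f_{P,1}\). The functions
\(\cN_P(\ell_P)\) are bounded in every \(C^j(Q_1)\) and are annihilated by
\(\pi_k\). So each derivative of the last right-hand side is \(O(d^{k+1})\).
By \eqref{eq:interior}, the derivatives of \(\hat u-\frac12\hat\ell^2\) of
order at most \(n\) are \(O(d^k)\) at \(e_m\). The same is then true of
\(\sqrt{2\hat u}-\hat\ell\).

We undo the dilation. Each derivative costs at most \(d^{-3}\), so the
derivatives of \(g(P\circ\cdot)-\ell_P\) of order at most \(n\) are
\(O(d^{k+1-3n})=O(d)\) at \(de_m\). Hence, in the part of \(\Omega_u\) near
the origin,
\[
 |D^jg|\leq C\quad(j\leq n),\qquad\tfrac12\leq\partial_{x_m}g\leq2 .
\]

\smallskip\noindent\emph{Step 4: conclusion.}
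For small \(R\), the equation \(g=z\) can be solved as \(x_m=\Psi(\tau,z)\) on
the convex set \(\{|\tau|<R,\ 0<z<R\}\). There \(\Psi_z\geq\frac12\), and the
derivatives of \(\Psi\) of order at most \(n\) are bounded. So \(\Psi\) is
\(C^{n-1}\) up to \(z=0\), where it equals \(\psi\). Consequently, near the
origin, \(\psi\) is \(C^{n-1}\) and \(g\) is \(C^{n-1}\) up to \(\Gamma_u\).

The neighborhood depends on \(n\). However, the argument applies for every
\(n\) at every regular point, and by Step~2 all free-boundary points near the
origin are regular. Thus, in one fixed neighborhood, \(\Gamma_u\) is a
\(C^\infty\) hypersurface transversal to \(e_m\), and \(g\) is \(C^\infty\) up
to it.
\end{proof}

\section{Gevrey estimates and proof of the main theorem}
\label{sec:gevrey}

We prove parts (ii) and (iii) of Theorem~\ref{thm:general} together, under the
normalization \eqref{eq:normalized}. Constants may now depend on \(u\) and
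\(s\). For (iii) we need an interior fact, proved by the classical argument
for the heat equation.

\begin{lemma}
\label{lem:interiorG}
Let \(m=1\) and \(s\geq2\). If \(\K u=f\in G^s\) in an open set, then
\(u\in G^s\) there.
\end{lemma}

\begin{proof}
Kolmogorov's fundamental solution vanishes for \(t\leq0\), and for \(t>0\) it
is
\[
 \mathcal E(x,y,t)=\frac{\sqrt3}{2\pi t^2}
 \exp\Bigl(-\frac{q(x,y/t)}t\Bigr),\qquad
 q(x,z)=\frac{x^2}4+3\Bigl(z+\frac x2\Bigr)^2 .
\]
It is analytic for \(t\neq0\). Let \(|(x,y)|\geq c_1>0\) and \(0<t\leq1\). On
the complex polydisc of radius \(\eta t\) about \((x,y,t)\), both \(t\) and the
vector \((x,y/t)\) change by a relative amount \(O(\eta)\). Since \(q\) is
positive definite, for small \(\eta\) the real part of \(q(x,y/t)/t\) stays
above \(c_2/t\), with \(c_2>0\). Cauchy's estimates give, for \(|\gamma|=N\),
\[
 |\partial^\gamma\mathcal E|\leq CN!\,(\eta t)^{-N}t^{-2}e^{-c_2/t}
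 \leq C^{N+1}(N!)^2 .
\]
Thus \(\mathcal E\in G^2(\R^3\setminus\{0\})\).

Let \(\chi\in G^2\) be a cutoff equal to \(1\) near a point \(Z_0\). Then
\(\K(\chi u)=\chi f+\phi\), where \(\phi\in C_0^\infty\) vanishes near
\(Z_0\). For \(Z\) near \(Z_0\),
\[
 -u(Z)=\int\mathcal E(W)(\chi f)(Z\circ W^{-1})\,dW
       +\int\mathcal E(W^{-1}\circ Z)\phi(W)\,dW .
\]
In both integrals \(W\) ranges over a bounded set, and the group products are
affine in \(Z\). The first integral is in \(G^s\) and the second is in \(G^2\).
\end{proof}

\subsection{The partial Legendre transform}

By part (i), \(u\) is smooth up to \(\Gamma_u\), \(u=u_{x_m}=0\) on
\(\Gamma_u\), and \(u_{x_mx_m}(0)=1\). Hence
\[
 H(Z)=(\tau,p),\qquad p=u_{x_m}(Z),
\]
is a diffeomorphism between neighborhoods of the origin in
\(\overline{\Omega_u}\) and in \(\{p\geq0\}\). Define \(v(\tau,p)=x_mp-u\).
Then \(v_p=x_m\) and \(\nabla_\tau v=-\nabla_\tau u\). In particular,
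\begin{equation}
\label{eq:trace}
 v(\tau,0)=0,\qquad v_p(\tau,0)=\psi(\tau).
\end{equation}
For \(i,j<m\) we have \(u_{x_mx_m}=1/v_{pp}\),
\(u_{x_ix_m}=-v_{x_ip}/v_{pp}\), and
\(u_{x_ix_j}=-v_{x_ix_j}+v_{x_ip}v_{x_jp}/v_{pp}\). With
\(\nu=(-\nabla_{x'}v_p,1)\), this gives
\begin{equation}
\label{eq:legendre}
 (\cL u-f)\circ H^{-1}=\frac{a\nu\cdot\nu}{v_{pp}}-J,
\end{equation}
where the data are evaluated at \((x',v_p,y,t)\) and
\[
 J=f+\sum_{i,j<m}a_{ij}v_{x_ix_j}+\sum_{i<m}b_iv_{x_i}-b_mp-c(pv_p-v)
   +x'\cdot\nabla_{y'}v+v_pv_{y_m}-v_t .
\]
The left-hand side of \eqref{eq:legendre} vanishes. Therefore \(J>0\) and
\begin{equation}
\label{eq:vpp}
 v_{pp}=F(V),\qquad
 V=(\tau,\,p,\,v,\,v_p,\,\nabla_\tau v,\,\nabla_{x'}v_p,\,D^2_{x'}v),
\end{equation}
where \(F=a\nu\cdot\nu/J\) is of class \(G^s\) near \(V(0)\). The last two
entries of \(V\) are absent if \(m=1\).

Define \(Lw=\cL(w\circ H)\circ H^{-1}\). Then
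\begin{equation}
\label{eq:linearized}
 Lw=\frac J{v_{pp}}\Bigl(w_{pp}
 -DF(V)\cdot(0,0,w,w_p,\nabla_\tau w,\nabla_{x'}w_p,D^2_{x'}w)\Bigr).
\end{equation}
To see this, note that \eqref{eq:legendre} is an identity for all smooth
functions with \(u_{x_mx_m}>0\), and that its right-hand side equals
\(-(J/v_{pp})(v_{pp}-F(V))\). Near a point with \(p>0\), the transform of
\(u+\theta\,w\circ H\) is \(v-\theta w+O(\theta^2)\). Differentiating at
\(\theta=0\) and using \eqref{eq:vpp} gives \eqref{eq:linearized}.

Fix a small \(R\in(0,1)\), and let \(D=\{|\tau|<R,\ 0\leq p<R\}\). Write
\(\xi=(x',p)\). For \(\zeta\in D\) and small \(r\), set
\(\cQ_r(\zeta)=H\bigl(Q_r(H^{-1}\zeta)\cap\overline{\Omega_u}\bigr)\).

\begin{lemma}
\label{lem:gain}
There are \(A_0\geq1\) and \(r_0,C>0\) with the following property. Let
\(\tilde w\) be smooth and vanish for \(p=0\), and let
\(w=\partial_e\tilde w\), where \(e\) is a coordinate vector in \(\tau\). If
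\(\zeta\in D\), \(A\geq A_0\), and \(0<A\rho\leq r_0\), then
\begin{equation}
\label{eq:gain}
 |w(\zeta)|+\rho|\nabla_\xi w(\zeta)|
 \leq C\sup_{\cQ_{A\rho}(\zeta)}
 \bigl(\rho^{-3}|\tilde w|+A^{-1}|w|+A\rho^2|Lw|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let \(r=A\rho\), \(Z=H^{-1}\zeta\), and
\(\Sigma=\sup_{\cQ_r(\zeta)}(|w|+r^2|Lw|)\). Extend \(w\circ H\) by zero to
the contact set and rescale \(Q_r(Z)\) to \(Q_1\). The function
\(h=r^{-1}(x_m-\psi)(Z\circ\delta_r\,\cdot)\) satisfies the assumptions of
Lemma~\ref{lem:boundary}, uniformly in \(Z\) and \(r\). Therefore
\[
 \osc_{\cQ_\varrho(\zeta)}w\leq C\Sigma\varrho/r,\qquad0<\varrho\leq r .
\]
Since \(H\) fixes \((y,t)\), letting \(\varrho\to0\) gives
\(\rho|\nabla_\xi w(\zeta)|\leq C\Sigma/A\).

By \eqref{eq:geo1}, the segment from \(\zeta-\rho^3e\) to \(\zeta\) lies in
\(\cQ_{A_0\rho}(\zeta)\) for a suitable \(A_0\). So \(w(\zeta)\) differs by at
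most \(C\Sigma/A\) from the mean of \(w\) over this segment. That mean is
\(\rho^{-3}\bigl(\tilde w(\zeta)-\tilde w(\zeta-\rho^3e)\bigr)\).
\end{proof}

\subsection{The induction on tangential derivatives}

We shall use, for \(2\leq l\leq N\),
\begin{equation}
\label{eq:comb}
 \sum_{\substack{j_1+\dots+j_l=N\\ j_i\geq1}}l!\,j_1!\cdots j_l!
 \ \leq\ 4^{l-1}l!\,(N-l+1)!\ \leq\ 8^l(N-1)! .
\end{equation}
The first inequality follows by induction on \(l\) from
\(\sum_{j=1}^{n-1}j!(n-j)!\leq4(n-1)!\). The second follows from
\(\binom N{l-1}\geq N\).

\begin{proof}[Proof of Theorem~\ref{thm:general}\textnormal{(ii)} and
\textnormal{(iii)}]
Define \(\iota\) and a weight \(d\) on \(D\) by
\[
 \begin{aligned}
  &\iota=1,&&d=R-\max\{|\tau|,p\}&&\text{in case (ii)},\\
  &\iota=0,&&d=R-|\tau|&&\text{in case (iii)}.
 \end{aligned}
\]
Let \(A\) be large. In this proof, \(C\) is independent of \(A\) and \(N\).
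Introduce the following functions on \(D\):
\begin{gather*}
 \lambda=A^9d^{-3},\qquad\rho_N=A^{-2}dN^{-s/3},\qquad
 M_N=\rho_N^\iota\lambda^{N-2}((N-1)!)^s,\\
 E_N=\max_{|\gamma|=N}
 \bigl(|\partial_\tau^\gamma v|+\rho_N|\nabla_\xi\partial_\tau^\gamma v|\bigr).
\end{gather*}
Then \(\rho_N\leq1\), and
\begin{equation}
\label{eq:scales}
 \rho_N^{-3}=A^{-3}\lambda N^s,\qquad
 N(A\rho_N)^{2-\iota}\leq d/A .
\end{equation}
The inequality uses \(s\geq3\) in case (ii) and \(s\geq2\) in case (iii). The
identity implies
\begin{equation}
\label{eq:weights}
 \rho_N^{-3}M_{N-1}\leq CA^{-3}M_N,\qquad
 \rho_N^{-1}M_N\leq\lambda^{N-1}(N!)^s .
\end{equation}
We claim that, if \(A\) is large enough, then
\begin{equation}
\label{eq:claim}
 E_N\leq M_N\quad\text{in }D\quad\text{for all }N\geq3 .
\end{equation}

\smallskip\noindent\emph{Step 1: setting up the induction.}
Since \(E_3\leq C\) and \(M_3\geq3^{-s/3}A^7\), the claim holds for \(N=3\).

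In case (iii) it also holds for all \(N\geq3\) at points with \(p\geq R/2\).
Indeed, Lemma~\ref{lem:interiorG} and the inverse function theorem in Gevrey
classes \cite{Kom} show that \(v\in G^s\) for \(p>0\). So
\(E_N\leq C^N((N-1)!)^s\) at those points, whereas
\(\lambda^{N-2}\geq A^{3N}\).

Now let \(N\geq4\), and assume \eqref{eq:claim} for the orders
\(3,\dots,N-1\). Put
\[
 \mu=\max\Bigl\{1,\ \sup_DE_N/M_N\Bigr\}.
\]
This is finite, because \(v\) is smooth on \(\overline D\) and \(M_N\) has a
positive lower bound. We must show that \(\mu=1\).

\smallskip\noindent\emph{Step 2: the nonlinear terms.}
Write \([V]_j=\max_{|\gamma|=j}|\partial_\tau^\gamma V|\). For \(j=1,2\) this
is bounded by \(C\). For \(j\geq3\), the form of \(V\) gives
\[
 [V]_j\leq C\bigl(\rho_j^{-1}E_j+\rho_{j+1}^{-\iota}E_{j+1}\bigr).
\]
Here we used that \(V\) contains no second derivatives in case (iii). By
\eqref{eq:weights} and the induction hypothesis,
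\[
 [V]_j\leq C\lambda^{j-1}(j!)^s\quad\text{for }1\leq j\leq N-2,
\]
and the same bound holds for \(j=N-1\) with an additional factor \(\mu\).

Let \(w=\partial_\tau^\gamma v\) with \(|\gamma|=N\), and apply
\(\partial_\tau^\gamma\) to \eqref{eq:vpp}. By \eqref{eq:linearized},
\((v_{pp}/J)Lw\) is the sum of those terms in Fa\`a di Bruno's formula that
contain \(D^lF\) with \(l\geq2\). Each such term has at most one factor of
order \(N-1\). We use \(|D^lF|\leq C^l(l!)^s\), and then \eqref{eq:comb}
together with \(s-1\geq1\):
\begin{align*}
 |Lw|&\leq\sum_{l=2}^NC^l(l!)^{s-1}\sum_{j_1+\dots+j_l=N}
        \frac{N!}{j_1!\cdots j_l!}\,[V]_{j_1}\cdots[V]_{j_l}\\
 &\leq\mu N!\sum_{l=2}^NC^l\lambda^{N-l}
        \sum_{j_1+\dots+j_l=N}(l!\,j_1!\cdots j_l!)^{s-1}\\
 &\leq\mu N!\,((N-1)!)^{s-1}\sum_{l=2}^NC^l\lambda^{N-l}.
\end{align*}
Since \(\lambda\geq A^9\geq2C\), the last sum is at most
\(2C^2\lambda^{N-2}\). Hence
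\begin{equation}
\label{eq:Lw}
 |Lw|\leq C\mu N\rho_N^{-\iota}M_N\quad\text{in }D .
\end{equation}

\smallskip\noindent\emph{Step 3: absorption.}
Let \(\zeta\in D\), with \(p<R/2\) in case (iii), and let
\(\rho=\rho_N(\zeta)\). Then \(A\rho\leq1/A\leq r_0\). By \eqref{eq:geo2} and
\eqref{eq:scales},
\[
 |d-d(\zeta)|\leq C(A\rho)^{2-\iota}\leq d(\zeta)/N
 \quad\text{on }\cQ_{A\rho}(\zeta).
\]
In case (iii) we used that \(\tau=(y,t)\), and we also have
\(p\leq R/2+C/A<R\) on this set. Thus \(\cQ_{A\rho}(\zeta)\subset D\) in both
cases.

Each of \(M_{N-1}\), \(M_N\), and \(\rho_N^{-\iota}M_N\) is a constant
multiple of \(d^{-n}\) for some \(0\leq n\leq3N\). On \(\cQ_{A\rho}(\zeta)\)
it is therefore at most \((1-1/N)^{-3N}\leq64\) times its value at \(\zeta\).
Write \(w=\partial_e\tilde w\), where \(\tilde w\) is a tangential derivative
of \(v\) of order \(N-1\). By \eqref{eq:trace}, \(\tilde w=0\) for \(p=0\).
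Lemma~\ref{lem:gain}, together with \eqref{eq:weights}, \eqref{eq:Lw}, and
\eqref{eq:scales}, gives
\[
 E_N(\zeta)\leq
 C\bigl(A^{-3}+\mu A^{-1}+\mu NA\rho^{2-\iota}\bigr)M_N(\zeta)
 \leq\frac{3C\mu}A\,M_N(\zeta).
\]
For \(A\geq6C\) we obtain \(\mu\leq\max\{1,\mu/2\}\). So \(\mu=1\), which
proves \eqref{eq:claim}.

Finally, \eqref{eq:trace}, \eqref{eq:claim}, and \eqref{eq:weights} give, for
\(|\tau|\leq R/2\) and \(|\gamma|=N\geq3\),
\[
 |\partial^\gamma\psi(\tau)|\leq(\rho_N^{-1}M_N)(\tau,0)
 \leq(8A^9R^{-3})^{N-1}(N!)^s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} with \(\cL=\K\), \(f=1\), and \(s=s_m\).
\end{proof}

\section{Optimality of the Gevrey exponent}
\label{sec:sharp}

In this section \(s=s_m\), and
\[
 (\sigma,\omega)=(t,1)\quad\text{if }m=1,\qquad
 (\sigma,\omega)=(-y_m,x_m)\quad\text{if }m\geq2 .
\]
The variable \(\sigma\) has homogeneous degree \(s\). On functions of
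\((x,\sigma)\) we have \(\K=\Delta_x-\omega\partial_\sigma\). Put
\[
 f=1+\chi_{\{x_1>1,\ \sigma>0\}},
\]
so that \(f=1\) for \(|x|<1\).

We shall apply Lemma~\ref{lem:comparison} on unbounded sets. On subsets of
\(\{|t|<n\}\) and of \(\{|x|<3\}\) we use, respectively,
\[
 \Xi_1=e^{(2m+1)t}(1+|x|^2+|y|^2)+\frac1{n-t},\qquad
 \Xi_2=(1+|y|^2+t^2)^{1/2}+3(9-|x|^2).
\]
In \(\{x_m>0,\ \sigma<\sigma_0\}\) we may add \((\sigma_0-\sigma)^{-1}\) to
either function, because \(\omega>0\) there. No boundary condition is then
needed on \(\{\sigma=\sigma_0\}\).

\begin{lemma}
\label{lem:example}
There is \(u\in C(\R^{2m+1})\) such that
\[
 \K u=f\chi_{\{u>0\}},\qquad0\leq u\leq U,\qquad
 u=U\ \text{ in }\{\sigma\leq0\}.
\]
Moreover, \(0\in\Gamma_u\), and \(u_{0,r}\to U\) uniformly in \(Q_1\) as
\(r\to0\).
\end{lemma}

\begin{proof}
We use penalization. Let \(\beta_\eta(z)=\min\{1,z_+/\eta\}\). Duhamel's
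formula and Picard iteration give a continuous solution of
\[
 \K w=f\beta_\eta(U+w)-\chi_{\{x_m>0\}}\ \text{ in }\{|t|<n\},\qquad
 w=0\ \text{ at }t=-n,
\]
with \(|w|\leq2(t+n)\). By \eqref{eq:lip}, \(U+w\) converges locally uniformly,
along a sequence \(\eta\to0\), to a function \(u^n\). It satisfies
\(0\leq\K u^n\leq f\), with \(\K u^n=f\) in \(\{u^n>0\}\) and \(\K u^n=0\) in
\(\{u^n<0\}\). Lemma~\ref{lem:comparison}, applied to \(-u^n\) and to
\(u^n-U\), gives \(0\leq u^n\leq U\).

In \(\{x_m>0,\ \sigma<0\}\) the bounded function \(U-u^n\) is a subsolution,
and it vanishes for \(x_m=0\) and for \(t=-n\). Hence it is zero, and
\(u^n=U\) for \(\sigma\leq0\).

Let \(u\) be a locally uniform limit of a subsequence of the \(u^n\). Then
\(0\leq\K u\leq f\), and \(\K u=f\) in \(\{u>0\}\). Since \(D_x^2u\) and
\(Yu\) are locally in \(L^2\), they vanish almost everywhere on \(\{u=0\}\).
This proves the first assertion, which implies \(0\in\Gamma_u\).

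If \(m=1\), then \(u=U\) in \(Q_1\). If \(m\geq2\), consider the
\(\K\)-harmonic polynomial \(x_m|x|^2+(2m+4)\sigma\) on the set
\(\{|x|<1,\ x_m>0,\ \sigma>0\}\). It dominates the subsolution \(U-u\) on the
boundary of this set, and hence inside. So \(0\leq U-u\leq Cr^3\) in \(Q_r\).
\end{proof}

\begin{lemma}
\label{lem:contact}
There is \(C>0\) such that, for every small \(\eps>0\), the function \(u\)
vanishes at a point with
\[
 |Z|\leq C\sqrt\eps,\qquad0<\sigma\leq\eps^{s-1},\qquad
 x_m\geq e^{-C/\eps}.
\]
\end{lemma}

\begin{proof}
We move a Hopf barrier along a thin tube, from the region where \(f=2\) to the
origin. Let \(T=\eps^{s-1}\), and for \(0\leq\sigma\leq T\) put
\[
 z(\sigma)=\eps e_m+(1-\sigma/T)(2e_1+\eps e_m)\in\R^m,\qquad
 X=\frac{x-z(\sigma)}\eps .
\]
Then \(T|z'|\leq3\). In the tube \(\mathcal T=\{0<\sigma<T,\ |X|<1\}\),
\begin{equation}
\label{eq:height}
 x_m>(1-\sigma/T)\,\eps .
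\end{equation}
The function \(\hat\omega=\eps^{2-s}\omega\) satisfies
\(0<\hat\omega\leq3\) in \(\mathcal T\), and \(\hat\omega\geq\frac12\) where
\(|X|\leq\frac12\).

Let \(\Phi(X)=e^{-\alpha|X|^2}-e^{-\alpha}\) with \(\alpha=2m+18\). Then
\(\Delta\Phi\geq9|\nabla\Phi|\) for \(\frac12\leq|X|\leq1\). So we can fix
\(\Lambda=\Lambda(m)\) such that
\(\Delta\Phi-9|\nabla\Phi|+\Lambda\hat\omega\Phi\geq0\) in \(\mathcal T\).
Define
\[
 \phi=\kappa(\sigma)\Phi(X),\qquad
 \kappa(\sigma)=\eps^3\min\{\sigma/\eps^s,1\}\,e^{-\Lambda\sigma/\eps^s}.
\]
For \(\sigma>\eps^s\),
\[
 \K\phi=\eps^{-2}\kappa\,
 \bigl(\Delta\Phi+\hat\omega\,Tz'\cdot\nabla\Phi+\Lambda\hat\omega\Phi\bigr)
 \geq0 .
\]
For \(\sigma<\eps^s\) there is one more term, which is at least
\(-3\eps\geq-1\). In that part of the tube \(x_1>1\), so \(f=2\). Therefore
\begin{equation}
\label{eq:super}
 \K(U-\phi)\leq f\quad\text{in }\mathcal T .
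\end{equation}

The minimum of \(U-\phi\) over \(|X|\leq1\) is continuous in \(\sigma\) and
positive at \(\sigma=0\). It is negative at \(\sigma=T\), because the ball
then touches \(\{x_m=0\}\) at the origin, and \(\phi\) grows linearly from
that point in the direction \(e_m\). Let \(\sigma_*\in(0,T)\) be the first
zero of this minimum, attained at \(x^*\). The point \(x^*\) is interior to
the ball, since \(U>0=\phi\) on its boundary. Hence, at \((x^*,\sigma_*)\),
\begin{equation}
\label{eq:touch}
 \tfrac12(x_m^*)^2=\phi\leq\eps^3,\qquad x_m^*=|\nabla_x\phi| .
\end{equation}
By \eqref{eq:height}, \(1-\sigma_*/T\leq\sqrt{2\eps}\). It follows that
\(|x^*|\leq C\sqrt\eps\) and \(\sigma_*>\eps^s\). Since
\(\Phi+|\nabla\Phi|\geq c_1>0\) on the closed unit ball, \eqref{eq:touch} also
gives
\[
 2x_m^*\geq\phi+|\nabla_x\phi|\geq c_1\kappa(\sigma_*)
 \geq c_1\eps^3e^{-\Lambda/\eps}.
\]

In \(\mathcal T\cap\{\sigma<\sigma_*\}\) we have \(U-\phi\geq0\). So \(u>0\)
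wherever \(u-(U-\phi)\) is positive, and by \eqref{eq:super} this difference
is a subsolution there. It is nonpositive for \(\sigma=0\) and for \(|X|=1\),
where \(\phi=0\). Lemma~\ref{lem:comparison} gives \(u\leq U-\phi\). By
continuity, \(u=0\) at every point with \(x=x^*\) and \(\sigma=\sigma_*\). We
take the point whose other coordinates are zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
In \(\{|x|<1\}\), the function \(u\) of Lemma~\ref{lem:example} is a bounded
solution of \eqref{eq:model} that vanishes for \(x_m\leq0\) and satisfies
\eqref{eq:normalized}. By Theorem~\ref{thm:main}, \eqref{eq:graph} holds near
the origin with a smooth \(\psi\), and \(\psi=0\) for \(\sigma\leq0\).

Suppose that \(\psi\in G^{s'}\) near the origin for some \(s'<s\). We may
assume \(s'>1\). Taylor's formula in \(\sigma\) gives
\(|\psi|\leq C^{N+1}(N!)^{s'-1}\sigma^N\) for \(\sigma>0\) and all \(N\).
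Optimizing in \(N\), we find \(c_1>0\) with
\(|\psi|\leq C\exp(-c_1\sigma^{-1/(s'-1)})\). At the points of
Lemma~\ref{lem:contact} we have \(x_m\leq\psi\). Hence
\[
 e^{-C/\eps}\leq C\exp\bigl(-c_1\eps^{-(s-1)/(s'-1)}\bigr)
\]
for all small \(\eps\). This is false, because \((s-1)/(s'-1)>1\).
\end{proof}

\section{Further remarks}
\label{sec:remarks}

For \eqref{eq:model}, the blow-up direction at a regular point \(P\) is
\(\nabla_x\sqrt{2u}(P)\), which is smooth along \(\Gamma_u\). By Taylor's
formula and \eqref{eq:geo2}, both estimates of \cite[Theorem~1.1]{NysB}
therefore hold with \(\beta=1\). Also, \(\nabla_yu\) and \(\partial_tu\) vanish
on the regular free boundary at a linear rate. The lack of such a trace is one
of the obstructions discussed in \cite[Section~9]{NysB}.

Jeon, Kim, and Oh \cite{JKO} verify the hypotheses of their theorem for the
American fixed-strike Asian option, away from the initial and terminal times
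and where the average exceeds the strike. The data are analytic there.
Combined with their work, Theorem~\ref{thm:general}(ii) raises the regularity
of that exercise boundary from \(C^{1,\gamma}\) to \(G^3\).

Our arguments use that the free boundary is transversal to a diffusion
direction. At boundaries in the transport variables, solutions of kinetic
equations and their quotients have only limited regularity, see \cite{KW}.

Some questions are not settled here. For \(m=1\) and variable coefficients we
have not treated the range \(2\leq s<3\). The only missing ingredient is the
interior statement of Lemma~\ref{lem:interiorG}. For \(m\geq2\),
Theorem~\ref{thm:sharp} concerns regularity in all variables jointly, and we
do not know whether \(x'\mapsto\psi(x',y,t)\) is analytic for fixed \((y,t)\).
Finally, our results say nothing about singular points.

\begin{thebibliography}{99}

\bibitem{Bow} D.~Bowman, \emph{Hypoelliptic regularization in the obstacle
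problem for the Kolmogorov operator}, arXiv:2501.14146.

\bibitem{BCM} M.~Bramanti, M.~C. Cerutti, and M.~Manfredini,
\emph{\(L^p\) estimates for some ultraparabolic operators with discontinuous
coefficients}, J. Math. Anal. Appl. \textbf{200} (1996), 332--354.

\bibitem{Caf} L.~A. Caffarelli, \emph{The regularity of free boundaries in
higher dimensions}, Acta Math. \textbf{139} (1977), 155--184.

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e, \emph{Fully nonlinear elliptic
equations}, Amer. Math. Soc., 1995.

\bibitem{CPS} L.~A. Caffarelli, A.~Petrosyan, and H.~Shahgholian,
\emph{Regularity of a free boundary in parabolic potential theory},
J. Amer. Math. Soc. \textbf{17} (2004), 827--869.

\bibitem{CLX} H.~Chen, W.-X. Li, and C.-J. Xu, \emph{Gevrey hypoellipticity
for linear and non-linear Fokker--Planck equations}, J. Differential Equations
\textbf{246} (2009), 320--339.

\bibitem{DGP} D.~Danielli, N.~Garofalo, and A.~Petrosyan, \emph{The
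sub-elliptic obstacle problem: \(C^{1,\alpha}\) regularity of the free
boundary in Carnot groups of step two}, Adv. Math. \textbf{211} (2007),
485--516.

\bibitem{DZ} M.~Derridj and C.~Zuily, \emph{Sur la r\'egularit\'e Gevrey des
op\'erateurs de H\"ormander}, J. Math. Pures Appl. \textbf{52} (1973),
309--336.

\bibitem{DS} D.~De Silva, \emph{Free boundary regularity for a problem with
right hand side}, Interfaces Free Bound. \textbf{13} (2011), 223--238.

\bibitem{DSS} D.~De Silva and O.~Savin, \emph{A note on higher regularity
boundary Harnack inequality}, Discrete Contin. Dyn. Syst. \textbf{35} (2015),
6155--6163.

\bibitem{DL} R.~A. DeVore and G.~G. Lorentz, \emph{Constructive
approximation}, Springer, 1993.

\bibitem{DPP} M.~Di Francesco, A.~Pascucci, and S.~Polidoro, \emph{The
obstacle problem for a class of hypoelliptic ultraparabolic equations},
Proc. R. Soc. A \textbf{464} (2008), 155--176.

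\bibitem{FNPP} M.~Frentz, K.~Nystr\"om, A.~Pascucci, and S.~Polidoro,
\emph{Optimal regularity in the obstacle problem for Kolmogorov operators
related to American Asian options}, Math. Ann. \textbf{347} (2010), 805--838.

\bibitem{Fri} A.~Friedman, \emph{On the regularity of the solutions of
nonlinear elliptic and parabolic systems of partial differential equations},
J. Math. Mech. \textbf{7} (1958), 43--59.

\bibitem{Hor} L.~H\"ormander, \emph{Hypoelliptic second order differential
equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{Ish} H.~Ishii, \emph{On the equivalence of two notions of weak
solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac.
\textbf{38} (1995), 101--120.

\bibitem{JKO} J.~Jeon, T.~Kim, and J.~Oh, \emph{Kolmogorov obstacle problems:
Euclidean free boundary regularity under a cone condition}, arXiv:2611.09428.

\bibitem{KW} K.~Kim and M.~Weidner, \emph{Boundary Harnack estimates of
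optimal order for kinetic Fokker--Planck equations}, arXiv:2606.10185.

\bibitem{KN77} D.~Kinderlehrer and L.~Nirenberg, \emph{Regularity in free
boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4}
(1977), 373--391.

\bibitem{KN78} D.~Kinderlehrer and L.~Nirenberg, \emph{Analyticity at the
boundary of solutions of nonlinear second-order parabolic equations},
Comm. Pure Appl. Math. \textbf{31} (1978), 283--338.

\bibitem{Kohn} J.~J. Kohn, \emph{Pseudo-differential operators and
hypoellipticity}, Proc. Sympos. Pure Math. \textbf{23} (1973), 61--69.

\bibitem{Kom} H.~Komatsu, \emph{The implicit function theorem for
ultradifferentiable mappings}, Proc. Japan Acad. Ser. A \textbf{55} (1979),
69--72.

\bibitem{NysA} K.~Nystr\"om, \emph{Boundary Harnack inequalities for
Kolmogorov equations in asymptotically cylindrical Lipschitz domains},
arXiv:2608.29813.

\bibitem{NysB} K.~Nystr\"om, \emph{Higher regularity of regular free
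boundaries for the Kolmogorov obstacle problem}, arXiv:2609.29676.

\bibitem{RS} L.~P. Rothschild and E.~M. Stein, \emph{Hypoelliptic differential
operators and nilpotent groups}, Acta Math. \textbf{137} (1976), 247--320.

\bibitem{Sav} O.~Savin, \emph{Small perturbation solutions for elliptic
equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{SY} O.~Savin and H.~Yu, \emph{Regularity of the singular set in the
fully nonlinear obstacle problem}, J. Eur. Math. Soc. \textbf{25} (2023),
571--610.

\end{thebibliography}

\end{document}
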